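# Eventual smoothness and convergence of the Calabi flow without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a Kähler class on a compact manifold contains an extremal metric. We prove that the weak Calabi flow from any smooth metric in the class is smooth after a finite time. Modulo the flow of the extremal vector field, it converges exponentially to an extremal metric. This proves Donaldson's convergence conjecture in all dimensions and removes the curvature hypothesis from Huang's theorem on toric manifolds. The main new tool is a higher-dimensional analogue of the Bondi mass, which gives an unconditional $C^0$ estimate along the flow.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$, scaled so that $\int_X\omega^n=1$. Let $\mathcal H$ be the space of smooth $\varphi$ with $\omega_\varphi=\omega+\sqrt{-1}\partial\bar\partial\varphi>0$. The Calabi flow is
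$$\partial_t\varphi=S_\varphi-\bar S,\tag{1.1}$$
where $S_\varphi=\operatorname{tr}_\varphi\operatorname{Ric}(\omega_\varphi)$ and $\bar S$ is its average. The *weak Calabi flow* $\Phi_t$ of Streets [St] and Berman–Darvas–Lu [BDL1] exists for all $t\ge0$ in the metric completion of $\mathcal H$. It agrees with the smooth flow as long as the latter exists.

Donaldson [Do] conjectured that a global solution of (1.1) converges when the class contains a constant scalar curvature (cscK) metric. In an extremal class one asks for convergence modulo the flow of the extremal vector field.

### Previous results

- Huang [Hu] proved exponential convergence for invariant metrics on analytically uniformly K-stable toric manifolds, assuming a uniform bound on the Riemann curvature. Székelyhidi [Sz] proved the analogue for classes with proper K-energy.
- Li–Wang–Zheng [LWZ1] obtained convergence theorems under global existence assumptions on surfaces, and in higher dimensions with a scalar curvature bound as well. Chen–Cheng [CC] showed that the flow extends while the scalar curvature is bounded.
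- The best result we know in all dimensions is due to Li–Zhang–Zheng [LZZ]. In an extremal class, the modified flow is global and converges exponentially if $\sup_t\|S\|_{L^p}<\infty$ for some $p>n$ and the initial potential is invariant under the extremal Killing field.
- Without curvature assumptions, convergence is known on Riemann surfaces [Chr] and near an extremal metric [CH1, HZ]. On complex surfaces there are recent results under Sobolev or energy bounds [LWZ2, LW]. In a cscK class, the weak flow converges in the $L^1$ Mabuchi distance [BDL1].
- A recent preprint [OA] constructs a finite-time singularity of (1.1) in the Fubini–Study class of $\mathbb{CP}^{10}$. So a theorem for all initial metrics must allow the flow to pass through singularities.

### New results

If $\omega$ is extremal, put $\theta=S_0-\bar S$. Let $\sigma_t$ be the flow of the real holomorphic vector field $V=\operatorname{Re}\nabla^{1,0}\theta$, which we call the extremal field of $\omega$. In the cscK case $\sigma_t=\mathrm{id}$.

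**Theorem A.** *Let $\omega$ be extremal, let $\varphi_0\in\mathcal H$ be arbitrary, and let $\varphi_t=\Phi_t\varphi_0$. There is $T<\infty$ such that $\varphi_t$ is a smooth solution of (1.1) for $t\ge T$. Moreover, there are an extremal metric $\omega_\infty\in[\omega]$ and $\lambda>0$ such that*
$$\|\sigma_{-t}^*\omega_{\varphi_t}-\omega_\infty\|_{C^m}\le C_me^{-\lambda t}\qquad(t\ge T,\ m\ge0).$$

No curvature bound, symmetry, smallness or smooth long-time existence is assumed.

**Corollary.**

1. *(Donaldson's conjecture.) In a cscK class, every global smooth Calabi flow converges exponentially in $C^\infty$ to a cscK metric. In an extremal class, its pull-back by $\sigma_{-t}$ converges in the same way to an extremal metric.*
2. *On an analytically uniformly K-stable toric manifold, the modified weak Calabi flow from any smooth metric is eventually smooth and converges exponentially to an extremal metric.*

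Part 2 follows because this stability condition implies the existence of a torus-invariant extremal metric [CC, He]; see [Ap]. It is the main theorem of [Hu] with the curvature and invariance hypotheses removed.

The key estimate holds in every Kähler class.

**Theorem B.** *Let $(X,\omega)$ be any compact Kähler manifold, $\varphi_0\in\mathcal H$, $\varphi_t=\Phi_t\varphi_0$, and $1<p<1+\frac1{n+1}$. Then for all $t\ge0$,*
$$\|\varphi_t\|_{L^\infty}+\log\|\omega_{\varphi_t}^n/\omega^n\|_{L^p}\le C(1+t).$$
*If $\omega$ is extremal, then $\|\sigma_{-t}^*\omega_{\varphi_t}^n/\omega^n\|_{L^p}\le C$.*

Sections 3–5 prove Theorem B by showing that a weighted $L^p$ norm of the volume form is almost monotone along the flow and log-convex along geodesics. Section 6 proves an $\varepsilon$-regularity theorem for the weak flow. Section 7 proves Theorem A.

## 2. Background

We write $\Delta_\varphi=g^{i\bar j}\partial_i\partial_{\bar j}$, $F_\varphi=\log(\omega_\varphi^n/\omega^n)$ and $\operatorname{Ent}(\varphi)=\int F_\varphi\,\omega_\varphi^n$. Put
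$$\mathcal W=\Big\{\varphi\in\bigcap_{q<\infty}W^{4,q}:\ \omega_\varphi>0\Big\}.$$
A family of potentials is *uniformly positive* if $\omega_\varphi\ge c\,\omega$ for a fixed $c>0$. We use the following known results.

**(F1) The metric** [Da]. The completion $(\mathcal E^2,d)$ of $\mathcal H$ for the Mabuchi $L^2$ metric is a CAT(0) space. It contains all bounded $\omega$-psh functions, and
$$C_n^{-1}d(u,v)^2\le\int(u-v)^2(\omega_u^n+\omega_v^n)\le C_n\,d(u,v)^2.\tag{2.1}$$

**(F2) Functionals.** Let $\beta$ be a closed real $(1,1)$-form with average trace $\bar\beta$. The functionals $E$ and $J_\beta$ vanish at $0$ and have differentials $\int\eta\,\omega_\varphi^n$ and $\int\eta(\operatorname{tr}_\varphi\beta-\bar\beta)\omega_\varphi^n$. Put $I(u,v)=\int(u-v)(\omega_v^n-\omega_u^n)$. For bounded potentials, integration by parts gives $J_\omega\ge0$ and
$$I(u,v)\ge\int\sqrt{-1}\,\partial(u-v)\wedge\bar\partial(u-v)\wedge\omega_v^{n-1},\tag{2.2}$$
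$$\int(u-v)\omega_u^n\le E(u)-E(v)\le\int(u-v)\omega_v^n,\tag{2.3}$$
$$\Big|J_\beta(u)-\int u(\operatorname{tr}_\omega\beta-\bar\beta)\omega^n\Big|\le C_n\sup|\beta|_\omega\;I(u,0).\tag{2.4}$$
The K-energy is $M=\operatorname{Ent}-J_{\operatorname{Ric}(\omega)}$, with differential $-\int\eta(S_\varphi-\bar S)\omega_\varphi^n$. The same formula gives its greatest lower semicontinuous extension to $\mathcal E^2$, which is convex [BB, BDL1]. Changing the base point in $\mathcal H$ changes $M$ by a constant.

**(F3) The weak flow** [AGS, St, BDL1]. For $\tau>0$, let $R_\tau x$ be the unique minimizer of $M+d(x,\cdot)^2/2\tau$. The maps $R_\tau$ and $\Phi_t=\lim_mR_{t/m}^m$ are 1-Lipschitz, and $\Phi_t$ is a continuous semigroup satisfying
$$d(\Phi_tx,z)^2-d(x,z)^2\le2t\big(M(z)-M(\Phi_tx)\big).\tag{2.5}$$
The slope $|\partial M|(x)=\sup_{z\ne x}(M(x)-M(z))_+/d(x,z)$ is finite on $\mathcal H$ and nonincreasing along the flow. For almost every time it equals the speed of the flow, and its square equals $-dM/dt$.

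**(F4) Geodesics** [Ch, Da]. Let $\varphi,\psi$ be $C^2$ Kähler potentials, and let $\gamma_s$, $0\le s\le1$, be the weak geodesic from $\varphi$ to $\psi$. It is convex in $s$ and depends continuously on its endpoints in the sup norm. Its initial velocity $\xi=\xi(\varphi,\psi)$ satisfies
$$\inf(\psi-\varphi)\le\xi\le\psi-\varphi,\qquad\int\xi\,\omega_\varphi^n=E(\psi)-E(\varphi),\qquad\int\xi^2\omega_\varphi^n=d(\varphi,\psi)^2.\tag{2.6}$$
For smooth endpoints, $\gamma$ is the $C^1$ limit of Chen's smooth $\varepsilon$-geodesics, which solve
$$(\ddot\gamma-|\partial\dot\gamma|_\gamma^2)\,\omega_\gamma^n=\varepsilon\,\omega^n.$$
For these, $\|\gamma\|_{C^1}$, $\ddot\gamma$ and $\operatorname{tr}_\omega\omega_\gamma$ are bounded independently of $\varepsilon$. Also for smooth endpoints, the differential of $\frac12d(\cdot,\psi)^2$ at $\varphi$ is $\eta\mapsto-\int\eta\,\xi\,\omega_\varphi^n$. Finally, for closed $\beta\ge0$ [BB, BDL2],
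$$(M+J_\beta)(\psi)\ge(M+J_\beta)(\varphi)+\int\xi\,(\bar S-S_\varphi+\operatorname{tr}_\varphi\beta-\bar\beta)\,\omega_\varphi^n.\tag{2.7}$$

**(F5) Monge–Ampère estimates.** If $f\in L^q$, $q>1$, is a probability density, then $\omega_u^n=f\omega^n$ has a unique bounded solution with $\sup u=0$. It is bounded in a fixed Hölder space in terms of $\|f\|_q$ [Ko, DD+]. If $\log f$ is bounded in $C^1$, then $u$ is bounded in every $W^{3,q}$ and uniformly positive [CH2].

There is $A>0$ such that $\int e^{-A(u-\sup u)}\omega^n$ is bounded over all $\omega$-psh $u$. On
$$\mathcal W(R)=\{\varphi\in\mathcal W:\ |\sup\varphi|+I(\varphi,0)\le R\},$$
this integral is bounded for *every* $A>0$ [BBEGZ, §1]. By (2.1), each $d$-bounded subset of $\mathcal W$ lies in some $\mathcal W(R)$.

**(F6) The Chen–Cheng estimate** [CC]. Let $\beta$ be a smooth closed real $(1,1)$-form. Suppose $\varphi\in\mathcal H$ satisfies $\Delta_\varphi F_\varphi=\operatorname{tr}_\varphi\beta-b$. Then for each $q<\infty$, the norms $\|F_\varphi\|_{W^{2,q}}$ and $\|\varphi-\sup\varphi\|_{W^{4,q}}$ are bounded in terms of upper bounds for $\|b\|_\infty$, $\sup|\beta|_\omega$ and $\operatorname{Ent}(\varphi)$. In particular, such potentials are uniformly positive.

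The estimate also holds for $\varphi\in\mathcal W$. Indeed, mollify $\varphi$ in charts at scale $\delta$. The coefficients of the fourth-order terms in $\Delta_\varphi F_\varphi$ are Lipschitz, so the commutator errors are $O(\delta^{1-2n/q})$ in $L^\infty$. The other terms are continuous. Hence the bound on $b$ is preserved up to $o(1)$.

**(F7) Local parabolic theory.**

(a) [CH1] For a uniformly positive set of potentials bounded in $C^{3,\alpha}$, there is $t_0>0$ such that their flows are smooth on $(0,2t_0]$. They have uniform $C^m$ bounds on $[t_0,2t_0]$ for every $m$.

(b) Let $v_t$, $0\le t\le1$, be a smooth solution of (1.1). Parabolic Schauder theory and the implicit function theorem give $\delta,C_0>0$ with the following property. For $s\in[0,\frac14]$, each smooth function within $\delta$ of $v_s$ in $C^{4,1/2}$ is the initial value of a smooth solution on $[s,1]$. These solutions are uniformly positive, and uniformly bounded in every $C^m$ on $[\frac12,1]$. The solution map is $C_0$-Lipschitz from $C^{4,1/2}$ to $L^\infty([s,1];C^{4,1/2})$.

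**Lemma 2.1.** *The velocity $\xi(\varphi,\psi)$ is continuous in $L^q$, $q<\infty$, under $C^2$ convergence of Kähler potentials. For $\varphi,\psi,u\in\mathcal W$, inequality (2.7) holds, and*
$$d(u,\psi)^2\ge d(\varphi,\psi)^2-2\int\xi(\varphi,u)\,\xi(\varphi,\psi)\,\omega_\varphi^n.\tag{2.8}$$

*Proof.* Let the endpoints converge. The velocities $\xi_j$ are uniformly bounded, and $\xi_j\le(\gamma^j_s-\varphi_j)/s$ by convexity. Letting $j\to\infty$ and then $s\to0$ gives $\limsup\xi_j\le\xi$ pointwise. By (2.6), $\int(\xi_j-\xi)\omega_\varphi^n\to0$. So $\xi_j\to\xi$ in $L^1$, and hence in $L^q$.

By approximation, it remains to prove (2.8) for smooth potentials. Along the geodesic $\gamma$ from $\varphi$ to $u$, the function $d(\gamma_s,\psi)^2$ is convex. For smooth $\eta$, (2.1) gives
$$d(\gamma_s,\varphi+s\eta)\le Cs\|\eta-\xi(\varphi,u)\|_\infty+o(s).$$
Letting $\eta\to\xi(\varphi,u)$ uniformly and using (F4), we find that the derivative of this convex function at $0$ is the last term of (2.8). ∎

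## 3. A mass functional

Fix $0<a<\frac1{n+1}$. Fix $k>0$ so large that
$$\chi=\operatorname{Ric}(\omega)+k\omega$$
is a Kähler metric with bisectional curvature at most $a$. This is possible because $\chi/k\to\omega$ smoothly, so the curvature of $\chi$ is $O(1/k)$. For $\varphi\in\mathcal W$ define
$$G=F_\varphi-k\varphi,\qquad w=e^{aG},\qquad B(\varphi)=\int w\,\omega_\varphi^n,\qquad y(\varphi)=\log B(\varphi).$$
On the round sphere, the same formula with $k=0$ and $a=\frac12$ is the Bondi mass of the Robinson–Trautman equation, whose monotonicity Chruściel used in [Chr].

We have $y(0)=0$ and
$$0\le(1+a)\log\|e^{F_\varphi}\|_{L^{1+a}(\omega^n)}\le y(\varphi)+ak\sup\varphi.\tag{3.1}$$
The differential of $y$ is
$$Dy_\varphi(\eta)=\frac1B\int\eta\,\big((1+a)\Delta_\varphi w-akw\big)\,\omega_\varphi^n,\tag{3.2}$$
which makes sense for $\eta\in L^2$. Write $[h]=\int h\,w\,\omega_\varphi^n$, and set
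$$P(\varphi)=B^{-1}\big[\max(-\Delta_\varphi G,0)\big].$$

**Proposition 3.1 (almost monotonicity).** *There are $c,C>0$ such that, for all $\varphi\in\mathcal W$,*
$$Dy_\varphi(S_\varphi-\bar S)\le C-cP(\varphi)^2.$$

*Proof.* Both sides are continuous in $W^{4,q}$ for large $q$, so we may assume $\varphi$ is smooth. Traces, norms and covariant derivatives refer to $\omega_\varphi$, and we compute in unitary frames. Put
$$\rho=\operatorname{Ric}(\omega_\varphi)+k\omega_\varphi,\qquad\hat S=\operatorname{tr}\rho=S_\varphi+nk,\qquad e=\operatorname{tr}\chi>0.$$
Then
$$H:=\sqrt{-1}\partial\bar\partial G=\chi-\rho,\qquad\Delta G=e-\hat S,\qquad a[|\partial G|^2]=[\hat S-e].\tag{3.3}$$
The last identity is $\int\Delta w\,\omega_\varphi^n=0$.

For a real $(1,1)$-form $\beta$, write $\beta(G)=\beta_{i\bar j}G_{\bar i}G_j$. If $\beta$ is closed, then $\nabla_j\beta_{i\bar j}=\nabla_i\operatorname{tr}\beta$. Integrating by parts twice gives
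$$\frac1a\int\operatorname{tr}\beta\;\Delta w\,\omega_\varphi^n=[\langle\beta,H\rangle+a\beta(G)].\tag{3.4}$$
Taking $\beta=\rho$, we get
$$\mathcal T:=\frac1a\int\hat S\,\Delta w\,\omega_\varphi^n=[\langle\rho,\chi\rangle-|\rho|^2+a\rho(G)].\tag{3.5}$$
We cancel the two terms of indefinite sign by adding two squares.

*First square.* Let $U_{ij}=G_{ij}+aG_iG_j$, so that $wU_{ij}=\nabla_j(wG_i)$. The Ricci identity gives
$$G_i\nabla_j\overline{U_{ij}}=G_i(\Delta G)_{\bar i}+\operatorname{Ric}(G)+aH(G)+a|\partial G|^2\Delta G.$$
Integration by parts gives
$$[|U|^2]=-[G_i\nabla_j\overline{U_{ij}}],\qquad-[G_i(\Delta G)_{\bar i}]=[(\Delta G)^2+a|\partial G|^2\Delta G].$$
Hence $[|U|^2]=[(\Delta G)^2-\operatorname{Ric}(G)-aH(G)]$. By (3.3), this is
$$[|U|^2]=\big[(e-\hat S)^2-(1-a)\rho(G)-a\chi(G)+k|\partial G|^2\big].\tag{3.6}$$

*Second square.* Let $\iota:(X,\omega_\varphi)\to(X,\chi)$ be the identity map. Its first derivatives satisfy $\langle\iota_i,\iota_j\rangle_\chi=\chi_{i\bar j}$. Its covariant second derivatives $\iota_{ij}$ are symmetric, and $e_i=\sum_j\langle\iota_{ij},\iota_j\rangle_\chi$. The Chern–Lu formula reads
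$$\Delta e=\sum|\iota_{ij}|_\chi^2+\langle\rho,\chi\rangle-ke-K,\qquad K=\sum_{i,j}\operatorname{Rm}^\chi(\iota_i,\bar\iota_i,\iota_j,\bar\iota_j)\le ae^2.$$
Put $N=a^{-1}\int e\,\Delta w\,\omega_\varphi^n$. Integrating by parts, expanding $\Delta w$, and using (3.4) give, respectively,
$$N=-[e_iG_{\bar i}]=[e\Delta G+ae|\partial G|^2]=[\langle\chi,H\rangle+a\chi(G)].\tag{3.7}$$
Let $Z_{ij}=\iota_{ij}+a(G_i\iota_j+G_j\iota_i)$. Then
$$|Z|^2=\sum|\iota_{ij}|_\chi^2+4a\operatorname{Re}(e_iG_{\bar i})+2a^2\big(e|\partial G|^2+\chi(G)\big).$$
By the Chern–Lu formula,
$$[|Z|^2]=-3aN+\big[-\langle\rho,\chi\rangle+ke+K+2a^2e|\partial G|^2+2a^2\chi(G)\big].$$
Substitute the second expression in (3.7) for $2N$, and the third for the remaining $N$. This gives
$$[|Z|^2]=\big[a^2\chi(G)-a|\chi|^2-(1-a)\langle\rho,\chi\rangle-2ae(e-\hat S)+ke+K\big].\tag{3.8}$$

*The identity.* Combine (3.5), (3.6) and (3.8), and use the last identity in (3.3). The terms $\rho(G)$, $\chi(G)$ and $\langle\rho,\chi\rangle$ cancel, leaving
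$$(1-a)\mathcal T+a[|U|^2]+[|Z|^2]=\big[-(1-a)|\rho|^2+a\hat S^2+k\hat S-a|\chi|^2-ae^2+K\big].\tag{3.9}$$
Since $|\rho|^2\ge\hat S^2/n$ and $K\le ae^2$,
$$(1-a)\mathcal T\le\Big[-\frac{1-(n+1)a}{n}\hat S^2+k\hat S\Big].$$
As $(n+1)a<1$, formula (3.2) now gives
$$B\cdot Dy_\varphi(S_\varphi-\bar S)=a(1+a)\mathcal T-ak[\hat S-nk-\bar S]\le[C-c\hat S^2].$$
Finally, $-\Delta G\le\hat S$ by (3.3), so $P^2\le B^{-1}[\hat S^2]$ by Cauchy–Schwarz. ∎

**Proposition 3.2 (convexity).** *For $\varphi,\psi\in\mathcal W$,*
$$y(\psi)\ge y(\varphi)+Dy_\varphi(\xi(\varphi,\psi)).$$

*Proof.* By Lemma 2.1 we may assume that $\varphi,\psi$ are smooth. We adapt the familiar computation for the K-energy along the Monge–Ampère foliation. Let $\gamma_s$ be the $\varepsilon$-geodesic, with metric $g$, and put
$$v=\dot\gamma,\quad c=\dot v-|\partial v|^2=\varepsilon e^{-G-k\gamma},\quad v^i=g^{i\bar j}v_{\bar j},\quad c^i=g^{i\bar j}c_{\bar j},\quad\mathcal L=\partial_s-v^i\partial_i.$$
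For any function $h$,
$$\frac d{ds}\int h\,\omega_\gamma^n=\int\mathcal Lh\;\omega_\gamma^n=\int\bar{\mathcal L}h\;\omega_\gamma^n.$$
Thus $B'=a[\mathcal LG]$ and $B''=a^2[|\mathcal LG|^2]+a[\bar{\mathcal L}\mathcal LG]$. By Cauchy–Schwarz,
$$y''\ge aB^{-1}[\bar{\mathcal L}\mathcal LG].$$

In a holomorphic chart, $G=\log\det g-k\phi+\eta$. Here $\phi$ is a local potential of $\omega_\gamma$ with $\dot\phi=v$, and $\eta$ is a local potential of $\chi$, independent of $s$. Direct differentiation gives
$$\bar{\mathcal L}v=c,\qquad\bar{\mathcal L}v^i=c^i,\qquad\bar{\mathcal L}\phi_i=0,\qquad\mathcal L\log\det g=\partial_iv^i.$$
It follows that
$$\bar{\mathcal L}\mathcal L\log\det g=\partial_ic^i+|\bar\partial\nabla^{1,0}v|^2,\qquad\bar{\mathcal L}\mathcal L\phi=c-c^i\phi_i,\qquad\bar{\mathcal L}\mathcal L\eta=-c^i\eta_i+\chi_{i\bar j}v^i\overline{v^j}.$$
Since $\partial_ic^i=\Delta c-c^i\partial_i\log\det g$, we obtain
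$$\bar{\mathcal L}\mathcal LG=|\bar\partial\nabla^{1,0}v|^2+\chi_{i\bar j}v^i\overline{v^j}+\Delta c-c^iG_i-kc.$$
We have $[\Delta c]=-a[c^iG_i]$ and
$$-\operatorname{Re}(c^iG_i)=c\big(|\partial G|^2+k\operatorname{Re}\langle\partial G,\partial\gamma\rangle\big)\ge-\tfrac{k^2}4\,c\,|\partial\gamma|_\gamma^2.$$
Therefore $[\bar{\mathcal L}\mathcal LG]\ge-C[c(1+|\partial\gamma|_\gamma^2)]$.

The bounds in (F4) give $1+|\partial\gamma|^2_\gamma\le Ce^{-F_\gamma}$, $c\le C$ and $B\ge C^{-1}$. Since $e^{F_\gamma}=\varepsilon/c$,
$$[c(1+|\partial\gamma|^2_\gamma)]\le C\int c\,e^{aF_\gamma}\omega^n=C\varepsilon^a\int c^{1-a}\omega^n\le C\varepsilon^a.$$
So $y''\ge-C\varepsilon^a$. Integrate twice and let $\varepsilon\to0$. ∎

## 4. Two elliptic estimates

Put $q=1+\frac a2$ and $r=\frac1q-\frac1{1+a}>0$. The first lemma is a logarithmic form of Kołodziej's estimate.

**Lemma 4.1.** *Let $\varphi\in\mathcal W$ and $f=e^{F_\varphi}$. If $\int e^{-A(\varphi-\sup\varphi)}\omega^n\le N$, then*
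$$\operatorname{osc}\varphi\le\frac1{Ar}\log\|f\|_{1+a}+C(A,N).$$

*Proof.* Assume $\sup\varphi=0$. Define $\ell$ by $\|f\|_{1+a}(Ne^{-A\ell})^r=\frac12$, and let $g=f\,1_{\{\varphi<-\ell\}}$. By the Hölder and Chebyshev inequalities, $\|g\|_q\le\frac12$.

Solve $\omega_u^n=(2g+b)\omega^n$ with $\sup u=0$, where $b\in[0,1]$ is the normalizing constant. By (F5), $u$ is continuous and $u\ge-C$. On the open set $O=\{\varphi+\ell<u\}$ we have $\omega_u^n\ge2\omega_\varphi^n$. The comparison principle gives $\int_O\omega_u^n\le\int_O\omega_\varphi^n$. Hence $O$ is empty, and $\varphi\ge-\ell-C$. ∎

**Lemma 4.2.** *If $\varphi\in\mathcal W(R)$ and $P(\varphi)\le P_0$, then $y(\varphi)$ and $\|\varphi\|_\infty$ are bounded in terms of $R$ and $P_0$.*

*Proof.* The function $\Delta_\varphi w$ has mean zero and is at least $aw\Delta_\varphi G$. So $\int|\Delta_\varphi w|\,\omega_\varphi^n\le2aP_0B$. Apply Proposition 3.2 with $\psi=0$. Since $|\xi(\varphi,0)|\le\|\varphi\|_\infty$, we get
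$$y(\varphi)\le C_1\|\varphi\|_\infty,\qquad C_1=2a(1+a)P_0+ak.$$
By (F5), Lemma 4.1 and (3.1), for every $A>0$,
$$\|\varphi\|_\infty\le\frac{y(\varphi)}{Ar(1+a)}+C(A,R).$$
Choose $A$ with $Ar(1+a)=2C_1$. ∎

## 5. The estimate along the weak flow

### Regularity of one minimizing step

Streets [St] derived the Euler–Lagrange equation for $R_\tau$. Li–Wang [LW] recently solved it in $C^{4,\alpha}$ for smooth $\psi$, and Hisamoto [Hi] solved a regularized version, both by degree theory. We include a short degree argument for the version we need.

**Proposition 5.1.** *Let $\psi\in\mathcal W$ and $\tau>0$. Then $R_\tau\psi\in\mathcal W$, and it is the unique solution in $\mathcal W$ of*
$$\tau(S_\varphi-\bar S)=-\xi(\varphi,\psi).\tag{5.1}$$

*Proof.* Suppose $\varphi\in\mathcal W$ solves (5.1), and let $u\in\mathcal H$. Add (2.7) for the pair $(\varphi,u)$, with $\beta=0$, to $1/2\tau$ times (2.8). This gives
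$$M(u)+d(u,\psi)^2/2\tau\ge M(\varphi)+d(\varphi,\psi)^2/2\tau.$$
By (F2) this extends to $u\in\mathcal E^2$, so $\varphi=R_\tau\psi$. It remains to find a solution.

Let $Y=\{F\in C^1:\int F\omega^n=0\}$. For $F\in Y$, let $\varphi$ solve $\omega_\varphi^n=\mathrm{const}\cdot e^F\omega^n$ with $E(\varphi)=E(\psi)$. Put $\xi=\xi(\varphi,\psi)$. Define $T_{s,\kappa}F=F'\in Y$ by
$$\Delta_\varphi(F'-\kappa\varphi)=s\,(\operatorname{tr}_\varphi\chi-\bar\chi+\xi/\tau).$$
The right side is bounded and has mean zero, by (2.6). By (F5), Lemma 2.1 and linear $W^{2,q}$ theory, $T$ is continuous and compact.

Move $(s,\kappa)$ linearly from $(0,0)$ to $(0,k)$, and then to $(1,k)$. Since $T_{0,0}=0$, the Leray–Schauder theorem gives a fixed point of $T_{1,k}$ once all fixed points along this path are bounded in $Y$. On the first segment the maximum principle gives $F=0$.

On the second segment, a fixed point lies in every $W^{2,q}$, so $\varphi\in\mathcal W$. It satisfies
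$$\Delta_\varphi G=s(\operatorname{tr}_\varphi\chi-\bar\chi+\xi/\tau).\tag{5.2}$$
By (3.3), this is equivalent to
$$S_\varphi-\bar S=(1-s)(\operatorname{tr}_\varphi\chi-\bar\chi)-s\xi/\tau,$$
which is (5.1) when $s=1$. In the rest of the proof, constants may depend on $\psi$ and $\tau$, but not on $s$.

By (2.7) with $\beta=(1-s)\chi$, and (2.6),
$$(1-s)(M+J_\chi)(\varphi)+s\big(M(\varphi)+d(\varphi,\psi)^2/\tau\big)\le C.$$
Here $M+J_\chi=\operatorname{Ent}+kJ_\omega\ge\operatorname{Ent}$. Also $M\ge\operatorname{Ent}-Cd(0,\cdot)$, by (2.1) and (2.4). Hence $\operatorname{Ent}(\varphi)\le C$.

Jensen's inequality and (F5) then give $\int(\sup\varphi-\varphi)\omega_\varphi^n\le C$. Together with $E(\varphi)=E(\psi)$ and (2.3), this puts $\varphi$ in a fixed $\mathcal W(R)$. In particular $\xi\ge\inf(\psi-\varphi)\ge-C$, so (5.2) gives $P(\varphi)\le C$. Lemma 4.2 bounds $\|\varphi\|_\infty$, and hence $\|\xi\|_\infty$.

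Now (F6) applies to (5.2), with $\beta=s\chi-k\omega$, and bounds $F$ in $C^1$. ∎

Propositions 3.1, 3.2 and 5.1 combine to give
$$y(R_\tau\psi)\le y(\psi)+\tau\big(C-cP(R_\tau\psi)^2\big)\qquad(\psi\in\mathcal W),\tag{5.3}$$
with $c,C$ independent of $\psi$ and $\tau$. This step follows the flow interchange idea of [MMS].

### Proof of Theorem B

Take $a=p-1$. By (5.3), $y(R^m_{t/m}\varphi_0)\le y(\varphi_0)+Ct$. By (F3), $d(\varphi_t,0)\le C(1+t)$, so $|\sup R^m_{t/m}\varphi_0|\le C(1+t)$ for large $m$. Now (3.1) and Lemma 4.1, with the universal exponent $A$ of (F5), give the first estimate for $R^m_{t/m}\varphi_0$.

By (F5), these potentials are equicontinuous. They therefore converge uniformly to $\varphi_t$, and their Monge–Ampère measures converge weakly. So the estimate passes to the limit.

Now let $\omega$ be extremal. Then $L_V\omega=\sqrt{-1}\partial\bar\partial\theta$. Define
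$$h_t=\int_0^t\sigma_s^*\theta\,ds,\qquad A_t\varphi=\sigma_t^*\varphi+h_t,$$
so that $\omega_{A_t\varphi}=\sigma_t^*\omega_\varphi$. The maps $A_t$ form a group of isometries of $\mathcal E^2$. They preserve $dM$ on $\mathcal H$, so they change $M$ by constants. Hence they commute with $R_\tau$ and $\Phi_s$, and preserve the slope. The *modified flow*
$$\Psi_t=A_{-t}\Phi_t$$
is thus a semigroup of 1-Lipschitz maps.

The path $h_t$ solves (1.1). It is also a geodesic, since $\ddot h_t=\sigma_t^*|\partial\theta|^2=|\partial\dot h_t|^2_{h_t}$. So $h_\tau$ solves (5.1) with $\psi=0$. Consequently both $A_{-\tau}R_\tau$ and $\Psi_t$ fix $0$.

For $\tau\le1$, put $\psi_j=(A_{-\tau}R_\tau)^j\varphi_0$. Then $d(\psi_j,0)\le d(\varphi_0,0)$. So all $\psi_j$ and $R_\tau\psi_j$ lie in one set $\mathcal W(R)$, independent of $j$ and $\tau$.

The identity $G_{A_t\varphi}=\sigma_t^*G_\varphi+G_{h_t}$ gives $y(A_{-\tau}\varphi)\le y(\varphi)+C\tau$. By (5.3),
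$$y(\psi_{j+1})\le y(\psi_j)+\tau\big(C'-cP(R_\tau\psi_j)^2\big).$$
If $cP(R_\tau\psi_j)^2\ge C'$, then $y(\psi_{j+1})\le y(\psi_j)$. Otherwise Lemma 4.2 bounds $y(R_\tau\psi_j)$, and so $y(\psi_{j+1})\le C''$. By induction,
$$y(\psi_j)\le\max\{y(\varphi_0),C''\}\qquad\text{for all }j\text{ and all }\tau\le1.\tag{5.4}$$
For $\tau=t/m$ we have $\psi_m\to\Psi_t\varphi_0$. Passing to the limit as before, $u_t=\Psi_t\varphi_0$ satisfies
$$\sup_{t\ge0}\big(\|u_t\|_\infty+\|\omega_{u_t}^n/\omega^n\|_{L^p}\big)<\infty.\tag{5.5}$$
This proves Theorem B. ∎

## 6. An $\varepsilon$-regularity theorem

**Proposition 6.1.** *Let $v^0_t$, $0\le t\le1$, be a smooth Calabi flow. Let $p>1$ and $K<\infty$. There is $\varepsilon_0>0$ with the following property. Suppose that $x_t=\Phi_tx_0$ satisfies*
$$d(x_0,v^0_0)\le\varepsilon_0,\qquad\|x_t\|_\infty+\|\omega_{x_t}^n/\omega^n\|_{L^p}\le K\quad(0\le t\le1).$$
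*Then $x_t$ is a smooth solution of (1.1) on $[\frac12,1]$. It is uniformly positive and bounded in every $C^m$ there, with constants independent of $x_0$.*

*Proof.* We approximate $x_t$ by smooth flows, halving the distance at each step, as in a Campanato iteration.

By (F5), the $x_t$ are bounded in some Hölder space $C^\mu$. In particular $t\mapsto x_t$ is continuous in the sup norm. Let $\delta$ be given by (F7b) for $v^0$. In Steps 1 and 2, $v_t$ is any smooth flow on $[s,1]$, $s\le\frac14$, which stays within $\delta$ of $v^0_t$ in $C^{4,1/2}$. Constants depend only on $v^0$, $p$, $K$ and the background.

*Step 1: dissipation of the distance.* Let $x$ be a continuous $\omega$-psh function, and put
$$\Gamma(x,v)=-\int(x-v)(S_v-\bar S)\,\omega_v^n+\|S_v-\bar S\|_\infty\,I(x,v).$$
If $x\in\mathcal H$, then $x-v-\xi(v,x)\ge0$, and its $\omega_v^n$-integral is at most $I(x,v)$, by (2.6) and (2.3). The first variation formula in (F4) therefore gives
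$$d(x,v_{t'})^2-d(x,v_t)^2\le2\int_t^{t'}\Gamma(x,v_r)\,dr\qquad(t<t').$$
This extends to continuous $x$ by uniform approximation from $\mathcal H$.

Take $x=x_{t'}$, and add (2.5) in the form
$$d(x_{t'},v_t)^2-d(x_t,v_t)^2\le2(t'-t)\big(M(v_t)-M(x_{t'})\big).$$
Let $t'\downarrow t$. The function $\Gamma$ is continuous along our paths, and $M$ is lower semicontinuous. So the upper right derivative satisfies
$$D^+d(x_t,v_t)^2\le2\big(\Gamma(x_t,v_t)+M(v_t)-M(x_t)\big).$$

Write $\phi=x_t-v_t$, $f=\omega_{x_t}^n/\omega_{v_t}^n$, $d=d(x_t,v_t)$ and $I=I(x_t,v_t)$. The formula for $M$ and (2.4), both with base point $v_t$, give
$$M(x_t)-M(v_t)\ge\int f\log f\;\omega_{v_t}^n-\int\phi\,(S_{v_t}-\bar S)\,\omega_{v_t}^n-CI.$$
The linear terms cancel, and we obtain
$$D^+d^2\le-2\int f\log f\;\omega_{v_t}^n+CI.$$

Let $Q=\int(\sqrt f-1)^2\omega_{v_t}^n$. Since $f\log f-f+1\ge(\sqrt f-1)^2$, the entropy integral is at least $Q$. By Cauchy–Schwarz and (2.1),
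$$I=\int\phi\,(1-\sqrt f)(1+\sqrt f)\,\omega_{v_t}^n\le C\sqrt Q\,d.\tag{6.1}$$
Hence
$$D^+d^2\le-Q+Cd^2.\tag{6.2}$$

*Step 2: halving the distance.* Set
$$N=n+3,\qquad b=\frac\mu{\mu+n},\qquad\kappa=\min\Big\{b,\frac1{2N}\Big\}.$$
Suppose $d(x_s,v_s)\le\varepsilon$ with $\varepsilon$ small, and put $\tau=\varepsilon^\kappa$. We claim that there are $t\in[s,s+\tau]$ and a smooth function $\zeta$ with
$$\|\zeta\|_{C^{4,1/2}}\le C\varepsilon^{1/2},\qquad d(x_t,v_t+\zeta)\le\varepsilon/2.\tag{6.3}$$

By contraction, $d\le\varepsilon$ on $[s,s+\tau]$. Since $d^2\ge0$, (6.2) gives a time $t$ in this interval with $Q\le C\varepsilon^2/\tau$. At that time, (2.1), (2.2) and (6.1) give
$$\|\phi\|_{L^2}\le C\varepsilon,\qquad\|\nabla\phi\|_{L^2}^2\le C\varepsilon^2\tau^{-1/2}.$$
Interpolation between $L^2$ and $C^\mu$ gives $\|\phi\|_\infty\le C\varepsilon^b\le C\tau$.

Let $\zeta$ be the $L^2(\omega^n)$ projection of $\phi$ onto the eigenspaces of $-\Delta_\omega$ with eigenvalue at most $1/\tau$. The embedding $W^{2N,2}\subset C^{4,1/2}$ gives
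$$\|\zeta\|_{C^{4,1/2}}\le C\tau^{-N}\varepsilon\le C\varepsilon^{1/2}.$$
In particular $v_t+\zeta\in\mathcal H$. Moreover,
$$\|\phi-\zeta\|_{L^2}^2\le C\tau\|\nabla\phi\|_{L^2}^2\le C\varepsilon^2\tau^{1/2},\qquad\|\phi-\zeta\|_\infty\le C\tau.$$
Using (2.1) and $f\le2+2(\sqrt f-1)^2$, we conclude that
$$d(x_t,v_t+\zeta)^2\le C\|\phi-\zeta\|_{L^2}^2+C\|\phi-\zeta\|_\infty^2\,Q\le C\varepsilon^2\tau^{1/2}.$$
For small $\varepsilon$ this proves (6.3).

*Step 3: iteration.* Let $\varepsilon_j=2^{-j}\varepsilon_0$ and $s_0=0$. Suppose $v^j$ is a smooth flow on $[s_j,1]$ with $d(x_{s_j},v^j_{s_j})\le\varepsilon_j$. Step 2 gives a time $s_{j+1}\in[s_j,s_j+\varepsilon_j^\kappa]$ and a function $\zeta_j$. Let $v^{j+1}$ be the smooth flow starting from $v^j_{s_{j+1}}+\zeta_j$ at time $s_{j+1}$. By (F7b),
$$\sup_{s_{j+1}\le t\le1}\|v^{j+1}_t-v^j_t\|_{C^{4,1/2}}\le C\varepsilon_j^{1/2}.$$
Choose $\varepsilon_0$ so small that $\sum\varepsilon_j^\kappa\le\frac14$ and $C\sum\varepsilon_j^{1/2}\le\delta$. Then the construction continues for all $j$.

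By contraction, $d(x_t,v^j_t)\le\varepsilon_j$ on $[\frac14,1]$. By (F7b), the $v^j$ are uniformly positive and bounded in every $C^m$ on $[\frac12,1]$. They therefore converge smoothly to $x$ there. ∎

## 7. Proof of Theorem A

Let $u_t=\Psi_t\varphi_0$, so that $\omega_{u_t}=\sigma_{-t}^*\omega_{\varphi_t}$. By (5.5) and (F5), this orbit is precompact in $C^0$. Hence its set $\Omega$ of $d$-limit points as $t\to\infty$ is nonempty. Also $\Psi_t\Omega\subset\Omega$.

**Step 1: $\Omega$ is bounded in $C^{3,\alpha}$ and uniformly positive.**

Let $\psi_j$ be any of the iterates in (5.4). By (5.3), $y(R_1\psi_j)\le C$. Also $d(R_1\psi_j,0)\le C$. By (3.1) and (F5), both $\psi_j$ and $R_1\psi_j$ have bounded sup norm and bounded entropy. By (5.1) and (2.6), $R_1\psi_j$ has bounded scalar curvature.

So (F6) shows that the potentials $R_1\psi_j$ are bounded in $C^{3,\alpha}$ and uniformly positive. The same holds for their limits $R_1u_t$, uniformly in $t$.

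Let $\ell(t)=|\partial M|(u_t)$, which is finite and nonincreasing. Put $\Theta=M+\frac12d(u_t,\cdot)^2$. By the definition of the slope,
$$\min\Theta\ge M(u_t)-\tfrac12\ell(t)^2.$$
By (F3),
$$\Theta(\Phi_1u_t)\le M(u_t)-\int_t^{t+1}\ell^2+\frac12\Big(\int_t^{t+1}\ell\Big)^2\le M(u_t)-\tfrac12\ell(t+1)^2.$$
The function $\Theta$ is strongly convex on a CAT(0) space, so $\Theta(z)-\min\Theta\ge\frac12d(z,R_1u_t)^2$. Therefore
$$d(u_{t+1},A_{-1}R_1u_t)^2=d(\Phi_1u_t,R_1u_t)^2\le\ell(t)^2-\ell(t+1)^2\longrightarrow0.$$
Thus every point of $\Omega$ is a limit of potentials $A_{-1}R_1u_t$, which proves the claim.

**Step 2: $\Omega$ contains a smooth fixed point of $\Psi$.**

By Step 1 and (F7a), there is $u\in\Omega$ whose forward orbit $\Psi_tu$ is smooth, uniformly positive and bounded in every $C^m$. Any point of $\Psi_{t_0}\Omega$ will do.

As usual for contraction semigroups [DS], $u$ is recurrent. Indeed, choose $s_j$ with $u_{s_j}\to u$ and $t_j=s_{j+1}-s_j\to\infty$. Then
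$$d(\Psi_{t_j}u,u)\le d(u,u_{s_j})+d(u_{s_{j+1}},u)\to0,$$
so $\Psi_{t_j}u\to u$ smoothly. The Calabi energy is invariant under $A_t$, and it strictly decreases along (1.1) unless the metric is extremal. Hence $\omega_u$ is extremal.

Let $V'$ be its extremal field, with flow $\sigma'_t$. Then
$$\omega_{\Psi_tu}=\sigma_{-t}^*\sigma_t'^*\omega_u,$$
and this metric has extremal field $\sigma_{-t}^*V'=e^{-t\operatorname{ad}V}V'$.

We show that $V'=V$. Let $J$ be the complex structure. Since $JV$ is Killing, $\operatorname{ad}V$ is diagonalizable with real eigenvalues on the space of holomorphic vector fields. Recurrence gives $e^{-t_j\operatorname{ad}V}V'\to V'$, which forces $[V,V']=0$. So $\omega_{\Psi_tu}=\exp(tZ)^*\omega_u$, where $Z=V'-V$.

The fields $JV$ and $JV'$ commute, and each is Killing for some metric. They therefore generate a compact torus. Both have zeros, so they are Hamiltonian for a Kähler metric invariant under this torus. In that metric $Z=\nabla z$ for some function $z$. Since $\omega^n\ge c\exp(tZ)^*\omega_u^n$ for all $t\ge0$,
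$$\frac d{dt}\int z\circ\exp(tZ)\;\omega^n=\int|Z|^2\circ\exp(tZ)\;\omega^n\ge c\int|Z|^2\,\omega_u^n.$$
The integral being differentiated is bounded, so $Z=0$.

Finally, we record a general observation.

> (∗) If $\nu\in\mathcal H$ and $\omega_\nu$ is extremal with field $V$, then $\Psi_t\nu=\nu$.

Indeed, $\omega_{\Psi_t\nu}=\omega_\nu$, so $\Psi_t\nu=\nu+bt$ for a constant $b$. Since $d(\Psi_t\nu,0)\le d(\nu,0)$, we have $b=0$.

In particular $u$ is fixed. So $d(u_t,u)$ is nonincreasing, and it tends to $0$ because $u\in\Omega$.

**Step 3: eventual smoothness.**

Apply Proposition 6.1 with $v^0_s=A_su$ and $x_s=\Phi_su_t=A_su_{t+s}$, $0\le s\le1$. By (5.5) and Step 2, its hypotheses hold for all large $t$, with a fixed $K$. So the flow is smooth for all large times, and $u_t$ is bounded in every $C^m$ there. Hence $u_t\to u$ in $C^\infty$.

**Step 4: the exponential rate.**

This is the standard argument for a normally stable equilibrium. We include it because no invariance is assumed. For large $t$,
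$$\dot u_t=\mathcal F(u_t),\qquad\mathcal F(\varphi)=S_\varphi-\bar S-\theta-V\varphi.$$
Norms and gradients now refer to $\omega_u$. Since $V$ is the extremal field of $\omega_u$, we have $D\mathcal F_u=-L$, where $L$ is the real part of the Lichnerowicz operator. This operator is self-adjoint and elliptic, and $\langle L\eta,\eta\rangle=\|\bar\partial\nabla^{1,0}\eta\|_{L^2}^2$. Let $\Pi$ be the orthogonal projection onto $\ker L$.

For $\eta\in\ker L$, put $Y=\operatorname{Re}\nabla^{1,0}\eta$. Then $JY$ is Killing and holomorphic, so $[Y,V]=0$. The potential
$$\nu(\eta)=u+\int_0^1\exp(sY)^*\eta\,ds$$
defines the metric $\exp(Y)^*\omega_u$, which is extremal with field $V$. By (∗), $\mathcal F(\nu(\eta))=0$.

The derivative of $\nu$ at $0$ is the inclusion of $\ker L$. By the inverse function theorem, for large $t$ there is $\eta_t\in\ker L$, tending to $0$, such that $x=u_t-\nu(\eta_t)$ satisfies $\Pi x=0$.

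Put $z=\mathcal F(u_t)=\mathcal F(u_t)-\mathcal F(\nu(\eta_t))$. As $t\to\infty$,
$$\|z+Lx\|_{L^2}\le o(1)\|x\|_{W^{4,2}}.$$
Ellipticity gives $\|x\|_{W^{4,2}}\le C\|z\|_{L^2}$, and then $\|\Pi z\|_{L^2}\le o(1)\|z\|_{L^2}$. Consequently $\langle Lz,z\rangle\ge c\|z\|^2_{W^{2,2}}$ for large $t$.

We have $\dot z=D\mathcal F_{u_t}z$, and the coefficients of $D\mathcal F_{u_t}$ converge smoothly to those of $-L$. So for large $t$,
$$\frac12\frac d{dt}\|z\|_{L^2}^2\le-\langle Lz,z\rangle+o(1)\|z\|_{W^{2,2}}^2\le-\frac c2\|z\|_{L^2}^2.$$
Thus $\dot u_t$, and hence $u_t-u$, decays exponentially in $L^2$. Interpolation with the uniform higher-order bounds gives decay in every $C^m$, at half this rate. Theorem A follows with $\omega_\infty=\omega_u$. ∎
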